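\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\title[Einstein-Boltzmann system at the big bang]
{\rm The Einstein-Boltzmann system with data at an isotropic singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\bbr}{\mathbb R}
\newcommand{\bbs}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}

\begin{document}

\begin{abstract}
We study the Einstein-Boltzmann system near an isotropic big bang singularity, without any symmetry assumption. The particles may be massive or massless, and the scattering kernel is any function bounded above and below by positive constants, which includes hard spheres. We prove that the gas necessarily leaves the singularity in local thermal equilibrium. We then show that the solutions are in one-to-one correspondence with pairs consisting of a Riemannian metric and a positive function on a closed three-manifold. These data are subject to no constraint and to no smallness condition. As a consequence, the Robertson-Walker solutions are characterized by a vanishing initial Weyl tensor together with a uniform initial temperature, and the first condition alone is not sufficient.
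\end{abstract}

\maketitle

\section{Introduction}
A gas in an expanding universe is subject to two competing effects. Collisions drive it towards equilibrium, while the expansion dilutes it and makes collisions rare. Towards the future the expansion can win. Lee \cite{L13} considered the Boltzmann equation in a given Robertson-Walker (RW) spacetime whose scale factor $R(t)$ grows so fast that, in particular, $R^{-3}$ is integrable, and constructed small global solutions with a Gaussian bound in the comoving momentum. The late-time behaviour has since been studied for spatially homogeneous solutions of the coupled Einstein-Boltzmann system, for instance in \cite{LLN,LN}, and for inhomogeneous massless gases on fixed RW backgrounds in \cite{STV}.

In this paper we turn to the other end of the evolution. Near the big bang one has $R\sim t^{1/2}$, so that $R^{-3}$ is not integrable, and the hot big bang model takes it for granted that the gas starts in thermal equilibrium. Lee and Rendall \cite{LR131} asked whether solutions of the Einstein-Boltzmann system reaching back to the big bang can be constructed. The Boltzmann equation is irreversible, and it is therefore natural to place the data on the singularity itself.

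The usual setting for this problem is that of isotropic, or conformal gauge, singularities \cite{GW}, which can be removed by rescaling the metric. They are motivated by the Weyl curvature hypothesis of Penrose \cite{P}. For a perfect fluid with a linear equation of state, the only datum is the rescaled metric of the singularity, and a solution whose Weyl tensor vanishes initially is RW \cite{AT1,CN}. For massless collisionless matter the datum is instead the whole initial distribution function, subject to an integral condition \cite{A,AT2}. Massive collisionless matter has been treated under spatial homogeneity \cite{T07}. Rendall \cite[Section 6.1]{R02} asked what happens for massive particles and for the Boltzmann equation, and whether the latter resembles the fluid case or the collisionless case. Following a suggestion of Rendall and Anguige, Tod \cite{T03} argued formally that the answer depends on the scattering kernel at high energies. Weak kernels should behave like collisionless matter. Strong kernels should force local equilibrium at the singularity, and the data should then reduce to the metric.

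The first of these alternatives has been proved for massless particles and a range of soft potentials, in the RW case by Lee, Nungesser and Tod \cite{LNT} and in the Bianchi I case by Lee, Nungesser, Stalker and Tod \cite{LNST}. To our knowledge the second alternative has remained open, and no inhomogeneous solution with data at the singularity has been constructed for any nonzero kernel. We note that the classical local existence theorem \cite{BCB} needs regular initial data and does not cover the physically motivated kernels, see \cite{LR13}.

We prove the second alternative for hard spheres and all comparable kernels, for any particle mass and without symmetry. Our main result is Theorem \ref{Thm}. It states that every solution with an isotropic singularity starts in local equilibrium, and that such solutions are parametrized exactly by a Riemannian metric $a$ and a positive function $\theta$, the rescaled initial temperature. Thus the result resembles the fluid case, but one free function of the matter survives, and it changes the conclusion about the Weyl tensor (Corollary \ref{Cor}).

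The main difficulty is that the collision term is more singular at the big bang than a Fuchsian equation allows. We first construct a solution to infinite order by combining the quasi-isotropic expansion of Lifshitz and Khalatnikov \cite{LK} with a Hilbert expansion. We then solve for a remainder which vanishes to infinite order, a strategy familiar from \cite{FL,R00}. Momentum derivatives are taken along the generators of the Lorentz group, as in the vector field method for transport equations \cite{FJS}, so that neither the post-collisional momenta nor the kernel is ever differentiated. Each derivative is weighted by one power of the conformal time, which makes all commutators Fuchsian. The one remaining singular term has a good sign. We exploit it in a polynomially weighted space by the splitting of Caflisch \cite{C}, see also \cite{GMM}.

The next two subsections recall the equations. In Section \ref{Sec preliminaries} we rescale them, state our assumptions and study the collision operator. The main theorem is proved in Section \ref{Sec main}.

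\subsection{The Einstein-Boltzmann system}
We use the signature $(-,+,+,+)$ and units with $8\pi G=c=1$. Greek indices take the values $0,\dots,3$ and Latin indices the values $1,2,3$. Momenta are described by their components in an orthonormal frame $e_\alpha$, with $\nabla_{e_\alpha}e_\beta=\Gamma^\delta_{\alpha\beta}e_\delta$. For particles of mass $m\geq0$ we put
\[
p=(p^1,p^2,p^3),\qquad p^0=\sqrt{m^2+|p|^2},\qquad v^\alpha=p^\alpha/p^0,
\]
and the point $p=0$ is excluded if $m=0$. With a cosmological constant $\Lambda\in\bbr$, the equations for the metric $g$ and the distribution function $f$ are
\begin{gather}
\Ric(g)=T-\tfrac12(\tr T)g+\Lambda g,\qquad T^{\alpha\beta}=\int fp^\alpha p^\beta\,\frac{dp}{p^0},\label{einstein}\\
v^\alpha\Big(e_\alpha f-\Gamma^i_{\alpha\beta}p^\beta\partial_{p^i}f\Big)=Q(f,f).\label{boltzmann}
\end{gather}
The vector field $\Gamma^i_{\alpha\beta}p^\beta\partial_{p^i}$ is a linear combination, with coefficients independent of $p$, of the Lorentz generators
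\[
Z_{0i}=p^0\partial_{p^i},\qquad Z_{ij}=p^i\partial_{p^j}-p^j\partial_{p^i}.
\]
We write $Z$ for any of them. They span the tangent space of the mass shell and have complete flows. They also preserve the algebra of polynomials in the bounded functions $v^i$ and $m/p^0$.

\subsection{The collision operator}
In an orthonormal frame the collision operator does not depend on the spacetime point. It is given by
\[
Q(f,h)=\int_{\bbr^3}\int_{\bbs^2}v_\phi\,\sigma(\varrho,\Theta)\Big(f(p')h(q')-f(p)h(q)\Big)\,d\omega\,dq,\qquad v_\phi=\frac{\varrho\sqrt s}{p^0q^0},
\]
and we write $Q=Q^+-Q^-$ for its gain and loss terms. Here $s=-(p_\alpha+q_\alpha)(p^\alpha+q^\alpha)$, $\varrho=\sqrt{s-4m^2}$ and $p'^\alpha+q'^\alpha=p^\alpha+q^\alpha$. The direction $\omega$ of $p'$ and the scattering angle $\Theta$ are measured in the centre of momentum frame. In place of explicit formulas for $p'$ and $q'$ we use the identity
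\begin{equation}\label{measure}
v_\phi\,d\omega\,dq\,dp=2s\,\delta^{(4)}(p^\alpha+q^\alpha-p'^\alpha-q'^\alpha)\,\frac{dp\,dq\,dp'\,dq'}{p^0q^0p'^0q'^0},
\end{equation}
see \cite{CK,S11}. It shows that the collision measure $v_\phi\sigma\,d\omega\,dq\,dp$ is Lorentz invariant. This measure is also unchanged when $(p,q)$ is exchanged with $(p',q')$, or $(p,p')$ with $(q,q')$. In particular $Q(f,h)+Q(h,f)$ is orthogonal to $1$ and $p^\alpha$. Finally, we have $s\leq4p^0q^0$ and $\varrho\sqrt s=2\sqrt{(p_\alpha q^\alpha)^2-m^4}$, whence
\begin{equation}\label{moller}
2\Big(1-\frac{p\cdot q}{p^0q^0}\Big)-\frac{2m}{q^0}\leq v_\phi\leq2\Big(1-\frac{p\cdot q}{p^0q^0}\Big)\leq4.
\end{equation}

\section{Preliminaries}\label{Sec preliminaries}
We begin by writing the equations in variables adapted to the singularity. We then state the assumptions and prove the facts about the collision operator which are needed later.

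\subsection{Change of variables}
Let $\Sigma$ be a closed orientable three-manifold with a smooth Riemannian metric $a$. Such a manifold is parallelizable, and we fix an $a$-orthonormal frame $E_i$. On $(0,\tau_0]\times\Sigma$ we consider metrics
\begin{equation}\label{metric}
g=\tau^2\big(-d\tau^2+\gamma(\tau)\big),\qquad\gamma(\tau)\to a\quad\text{as}\quad\tau\to0.
\end{equation}
These are Gaussian coordinates with proper time $\tau^2/2$, as in \cite{LNST}. We put
\[
V_0=\tau\partial_\tau,\qquad V_i=\tau E_i.
\]
We use the parallel frame $e_0=\tau^{-1}\partial_\tau$, $e_i=\tau^{-1}\hat e_i$, where
\begin{equation}\label{frame}
V_0\hat e_i=-\kappa_{ij}\hat e_j,\qquad\hat e_i\to E_i\quad\text{as}\quad\tau\to0,\qquad\kappa_{ij}=\tfrac12(V_0\gamma)(\hat e_i,\hat e_j).
\end{equation}
The second fundamental form of the slices is $\tau^{-2}(\delta_{ij}+\kappa_{ij})$.

The rescaled momentum, mass and collision operator are
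\[
k^\alpha=\tau p^\alpha,\qquad\mu=m\tau,\qquad\cQ=\tau^3Q.
\]
In the variable $k$, the operator $\cQ$ is the collision operator for the mass $\mu$ and the kernel $\sigma(\varrho/\tau,\Theta)$. We denote the four rescaled momenta of a collision by $k,k_*,k',k_*'$. The derivative $V_0$ is always taken at fixed $p$, and the corresponding derivative at fixed $k$ is
\[
D=V_0-v^iZ_{0i}.
\]
For a function $F$ we define the moments
\[
\langle F\rangle=\big(N[F],J^i[F],\rho[F]\big)=\int(1,k^i,k^0)F\,dk,\qquad\hat T^{\alpha\beta}[F]=\int Fk^\alpha k^\beta\,\frac{dk}{k^0},
\]
so that $\hat T[f]=\tau^4T$. The spatial components of \eqref{einstein}, multiplied by $\tau^4$, read $\cE=0$, where
\begin{equation}\label{E}
\begin{split}
\cE_{ij}={}&V_0\kappa_{ij}+(1+\tr\kappa)(\delta_{ij}+\kappa_{ij})+\tau^2\Ric(\gamma)(\hat e_i,\hat e_j)\\
&-\hat T_{ij}[f]+\big(\tfrac12\tr\hat T[f]-\Lambda\tau^4\big)\delta_{ij}.
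\end{split}
\end{equation}
The other components involve
\begin{equation}\label{R0}
\tau^4\Ric_{00}=3-V_0\tr\kappa-|\kappa|^2,\qquad\tau^4\Ric_{0i}=\tau(\operatorname{div}_\gamma\kappa-d\tr\kappa)(\hat e_i).
\end{equation}
The Boltzmann equation, multiplied by $\tau^2$, reads $\cB=0$, where
\begin{equation}\label{B}
\cB=Df-\kappa_{ij}v^jZ_{0i}f+\tau v^i\big(\hat e_i+\hat\Gamma_i^{jl}Z_{jl}\big)f-\tau^{-1}\cQ(f,f),
\end{equation}
and the $\hat\Gamma_i^{jl}$ are constant multiples of the connection coefficients of $\gamma$ in the frame $\hat e_i$. The factor $\tau^{-1}$ in \eqref{B} is the non-Fuchsian singularity mentioned above.

\subsection{Main assumptions}
The mass $m\geq0$ and the constant $\Lambda$ are arbitrary. The remaining assumptions are as follows.
\medskip

\noindent{\bf Scattering kernel.} The function $\sigma$ is measurable, and there are constants $\sigma_1,\sigma_2$ with
\begin{equation}\label{kernel}
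0<\sigma_1\leq\sigma(\varrho,\Theta)\leq\sigma_2.
\end{equation}
Hard spheres correspond to a constant $\sigma$.
\medskip

\noindent{\bf Weight function.} For a positive function $w(k)$ let $H(w)=L^2(w^{-1}dk)$. We write $H_j=H\big((1+k^0)^{-2j}\big)$, with norm $|\cdot|_j$, and we fix
\begin{equation}\label{ell}
\ell\geq128(\sigma_2/\sigma_1)^2+3.
\end{equation}
Let $Y$ stand for any of $V_0$, $E_i$, $Z$, and let $Y^I$ be a product of $|I|$ of them. A smooth function $F(\tau,x,p)$ belongs to $\cO^n$ if
\[
\sup_{x\in\Sigma}|Y^IF|_\ell\leq C_I\tau^n\quad\text{for every }I.
\]
For functions of $(\tau,x)$, and for frame components of tensors, we use the same definition with the absolute value in place of $|\cdot|_\ell$. A function is \emph{flat} if it belongs to $\cO^n$ for all $n$. Taking moments preserves $\cO^n$, and so does multiplication by $v^i$ or $m/p^0$. Since $Dk^0=\mu^2/k^0=\mu\,m/p^0$, we have
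\begin{equation}\label{moments D}
\langle DF\rangle-V_0\langle F\rangle\in\cO^{n+1},\qquad\tr\hat T[F]\in\cO^{n+1}\qquad\text{for }F\in\cO^n.
\end{equation}

\noindent{\bf Isotropic singularity.} A smooth solution of \eqref{einstein}--\eqref{boltzmann} has an \emph{isotropic singularity} if $g$ has the form \eqref{metric} and, in the frame \eqref{frame},
\begin{equation}\label{isotropic}
\gamma-a\in\cO^1,\qquad0\leq f\in\cO^0.
\end{equation}
The first condition holds, for instance, if $\gamma$ is smooth up to $\tau=0$. It implies $\kappa\in\cO^1$ and $\hat e_i-E_i\in\cO^1$. Conversely, any symmetric $\kappa\in\cO^1$ determines $\hat e_i$ by the linear equation in \eqref{frame}, and hence a metric with $\gamma-a\in\cO^1$. The second condition is only a bound with a polynomial weight. We do not assume that $f$ has a limit, or that it is close to an equilibrium.
\medskip

\noindent{\bf Equilibrium.} For a positive function $\theta\in C^\infty(\Sigma)$ we define the local Maxwell-J\"uttner distribution
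\begin{equation}\label{M}
M=M_\theta=\frac1{8\pi\theta^4}\,e^{-k^0/\theta},
\end{equation}
whose physical temperature is $\theta/\tau$. We have $M\in\cO^0$ and $\cQ(M,M)=0$. Since $Dk^0=\mu^2/k^0$ and $|k|^{-1}$ is locally square integrable,
\begin{equation}\label{M moments}
DM\in\cO^2,\qquad N[M]-\theta^{-1}\in\cO^2,\qquad\hat T[M]-\operatorname{diag}(3,1,1,1)\in\cO^2.
\end{equation}
With $\nu[F]=\iint v_\phi\sigma F(k_*)\,d\omega\,dk_*$ and $\nu=\nu[M]$, the linearized operator is
\begin{gather*}
LF=\cQ(M,F)+\cQ(F,M)=KF-\nu F,\\
KF=K^+F-M\nu[F],\qquad K^+F=\cQ^+(M,F)+\cQ^+(F,M).
\end{gather*}
Let $PF$ be the element of $\operatorname{span}\{M,k^\alpha M\}$ which has the same moments $\langle\cdot\rangle$ as $F$. The projection $P$ is orthogonal in $H(M)$, preserves $\cO^n$, and satisfies $PL=LP=0$.

In what follows $\tau_0$ will be decreased finitely many times, and we always assume $\mu\leq1$. Constants are uniform in $(\tau,x)$.

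\subsection{Basic lemmas}
The estimates below are uniform as $\mu\to0$. The linearized operator has been studied in \cite{DE,GS} for a fixed positive mass and in \cite{STV} for massless hard spheres. We denote by $\cQ_1^+$ the gain term for $\sigma=1$. It is symmetric in its two arguments.

\begin{lemma}\label{Lem gain}
If $F,G\geq0$ and $G$ depends only on the energy, then
\begin{equation}\label{carleman}
\cQ_1^+(F,G)(k)\leq\frac{16\pi}{k^0}\int\frac{F(k')}{|k-k'|}\int_{(k^0-k'^0)_+}^\infty zG(z)\,dz\,dk'.
\end{equation}
The operator $h\mapsto M^{-1/2}\cQ_1^+(M^{1/2}h,M)$ has an integral kernel which converges almost everywhere as $\mu\to0$ and is bounded by
\begin{equation}\label{kernel bound}
C|k|^{-1/2}|k'|^{-1/2}\,|k-k'|^{-1}e^{-|k-k'|/C}.
\end{equation}
\end{lemma}
\begin{proof}
We use \eqref{measure}. The spatial part of the delta function gives $k_*'=k_*+k-k'$. We parametrize $k_*$ by $k_*^0$, by $z=k_*'^0$ and by the azimuth $\phi$ around $k-k'$, so that $dk_*=k_*^0z|k-k'|^{-1}dk_*^0\,dz\,d\phi$. The remaining delta function gives $k_*^0=z-k^0+k'^0$, and
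\[
\cQ_1^+(F,G)(k)=\frac2{k^0}\int\frac{F(k')}{k'^0|k-k'|}\iint s\,G(z)\,d\phi\,dz\,dk'.
\]
Here $z$ takes the values for which $|k_*|$, $|k_*'|$ and $|k-k'|$ are the sides of a triangle. In particular $z\geq(k^0-k'^0)_+$, and \eqref{carleman} follows from $s\leq4k'^0z$.

Since $M(k')M(k_*')=M(k)M(k_*)$, the kernel in the second statement is
\[
\frac2{k^0k'^0|k-k'|}\iint s\sqrt{M(k_*)M(k_*')}\,d\phi\,dz.
\]
We obtain \eqref{kernel bound} from $s\leq4(k^0k'^0k_*^0z)^{1/2}$ and $k_*^0+z\geq|k-k'|$. For non-parallel $k,k'$ the integrand and the domain converge as $\mu\to0$, and dominated convergence applies.
\end{proof}

\begin{lemma}\label{Lem bilinear}
The operators $\cQ^\pm$ are bounded bilinear operators on $H_{\ell-1}$, $H_\ell$ and $H(M)$, and
\begin{equation}\label{tame}
|\cQ^\pm(F,G)|_\ell\leq C\big(|F|_\ell|G|_{\ell-1}+|F|_{\ell-1}|G|_\ell\big).
\end{equation}
For $F,G\in\cO^0$ we have
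\begin{equation}\label{leibniz}
Y\cQ(F,G)=\cQ(YF,G)+\cQ(F,YG)+c_Y\cQ(F,G),
\end{equation}
where $c_Y=3$ for $V_0$, $c_Y=-v^i$ for $Z_{0i}$, and $c_Y=0$ otherwise. Consequently $\cQ$ maps $\cO^n\times\cO^{n'}$ into $\cO^{n+n'}$.
\end{lemma}
\begin{proof}
The loss term is controlled by $|\nu[G]|\leq C\|G\|_{L^1}$. For the gain term, the Cauchy-Schwarz inequality and the symmetry of the collision measure give
\begin{equation}\label{CS}
\cQ_1^+(F,G)^2\leq\cQ_1^+(w_1,w_2)\,\cQ_1^+\Big(\frac{F^2}{w_1},\frac{G^2}{w_2}\Big),\qquad
\|\cQ_1^+(F,G)\|_{L^1}\leq16\pi\|F\|_{L^1}\|G\|_{L^1}.
\end{equation}
Thus $\cQ^+$ is bounded on $H(w)$ whenever $\cQ_1^+(w,w)\leq Cw$. This is clear for $w=M$. Let $w=(1+k^0)^{-2j}$ with $j\geq3$. For $k^0\leq1$ we use $w(k')w(k_*')\leq w(k_*)$. For $k^0\geq1$ we may assume by symmetry that $k_*'^0\geq k'^0$, and hence that $k_*'^0\geq k^0/2$. Then \eqref{carleman} gives
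\[
\cQ_1^+(w,w)\leq\frac C{k^0}(1+k^0)^{2-2j}\int\frac{w(k')}{|k-k'|}\,dk'\leq Cw.
\]
The estimate \eqref{tame} follows from the case $j=\ell-1$ and $k^0\leq k'^0+k_*'^0$.

The operator $Q$ is bounded on $L^1$ and independent of $(\tau,x)$, and $p^0Q$ commutes with Lorentz transformations. Differentiation in $L^1$ gives \eqref{leibniz}.
\end{proof}

\begin{lemma}\label{Lem splitting}
Let $\nu_0=4\pi\sigma_1N[M]$. For small $\tau$ we have $\nu\geq\nu_0$. There is a constant $R_0$ such that $\one_{|k|>R_0}K$ and $\one_{|k|>R_0}K^+$ have norm at most $\nu_0/2$ on each of $H_{\ell-1}$, $H_\ell$ and $H(M)$. Moreover,
\begin{equation}\label{K pointwise}
|KF(k)|+|K^+F(k)|\leq C|k|^{-1}|F|_{\ell-1}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{moller} and the isotropy of $M$, we have $\nu\geq4\pi\sigma_1(2N[M]-C\mu)\geq\nu_0$. We also have $|K^+F|\leq2\sigma_2\cQ_1^+(|F|,M)$, and \eqref{K pointwise} follows from \eqref{carleman}. The norm of $F\mapsto\one_{|k|>R_0}M\nu[F]$ tends to zero as $R_0\to\infty$ in all three spaces, so it remains to consider $K^+$.

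The function $|k|^{-1}e^{-|k|/C}$ belongs to $L^1\cap L^2$, and $|k|^{-1/2}$ belongs to $L^2+L^\infty$. By Young's inequality, the restriction of the kernel \eqref{kernel bound} to $|k|>R_0$, or to $|k'|>R_0$, therefore has norm $O(R_0^{-1/2})$ on $L^2$. This settles the case of $H(M)$.

Let $w=(1+k^0)^{-2j}$ with $j\in\{\ell-1,\ell\}$. By \eqref{carleman},
\[
\frac{\cQ_1^+(M,w)}w\leq\frac{16\pi}{2j-2}\int M(k')\,\frac{(1+k^0)^2}{k^0|k-k'|}\Big(\frac{1+k^0}{1+(k^0-k'^0)_+}\Big)^{2j-2}dk'.
\]
The last factor is at most $(1+k'^0)^{2j-2}$, so the region $|k'|>|k|^{1/2}$ contributes $o(1)$ as $|k|\to\infty$. On the complement the factors following $M$ tend to $1$ uniformly. Hence the integral tends to $N[M]$. By \eqref{CS} with $w_1=M$ and $w_2=w$, the norm of $\one_{|k|>R_0}K^+$ on $H_j$ is at most
\[
32\pi\sigma_2N[M](2j-2)^{-1/2}+o(1)\quad\text{as}\quad R_0\to\infty.
\]
By \eqref{ell} the first term is strictly smaller than $\nu_0/2$.
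\end{proof}

The following description of the collision invariants is classical. We include a proof because we need it on open subsets of the light cone.

\begin{lemma}\label{Lem invariants}
Let $\mu=0$, let $\cU\subset\bbr^3\setminus\{0\}$ be open, and let $\psi\in C^1(\cU)$. Suppose that $\psi(k)+\psi(k_*)=\psi(k')+\psi(k_*')$ for all collisions with momenta in $\cU$ and $k,k_*$ not parallel. Then there is a constant covector $\beta$ such that $\psi-\beta_\alpha k^\alpha$ is locally constant.
\end{lemma}
\begin{proof}
We regard momenta as null vectors and use the Minkowski product. For $k\in\cU$, the covectors which agree with $d\psi(k)$ on the tangent space $k^\perp$ form an affine line $l_k$ with direction $k$. The tangent space at $(k,k_*)$ to the sphere of post-collisional pairs consists of the pairs $(\xi,-\xi)$ with $\xi\in k^\perp\cap k_*^\perp$. Hence $d\psi(k)=d\psi(k_*)$ on $k^\perp\cap k_*^\perp$, which means that $l_k$ and $l_{k_*}$ intersect.

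Fix non-parallel $k_1,k_2\in\cU$, and let $\beta$ be the common point of $l_{k_1}$ and $l_{k_2}$. If $k\notin\operatorname{span}\{k_1,k_2\}$, then $l_k$ meets both lines and does not lie in their plane, so it passes through $\beta$. Such $k$ are dense in $\cU$, and the lemma follows.
\end{proof}

\begin{lemma}\label{Lem inverse}
The operator $L$ is self-adjoint and nonpositive on $H(M)$. For small $\tau$ the inverse $\cG=(L-P)^{-1}$ exists and is uniformly bounded on $H_{\ell-1}$ and $H_\ell$. It preserves $\cO^n$, and $L\cG=\cG L=1-P$.
\end{lemma}
\begin{proof}
For $F=M\psi$ the symmetries of the collision measure give
\[
(LF,F)_{H(M)}=-\frac14\iiint v_\phi\sigma M(k)M(k_*)\Big(\psi(k')+\psi(k_*')-\psi(k)-\psi(k_*)\Big)^2d\omega\,dk_*\,dk,
\]
and similarly for the associated bilinear form. This proves the first statement.

We next show that $L-P\leq-c<0$ on $H(M)$. By the above formula and scaling, we may assume $\sigma=1$ and $\theta=1$. We conjugate with $M^{1/2}$, so that all operators act on $L^2(dk)$. The bound \eqref{kernel bound} is square integrable on bounded sets, and the remaining part has small norm, as we saw in the proof of Lemma \ref{Lem splitting}. Hence $K^+$ is compact, and by Lemma \ref{Lem gain} it converges in norm as $\mu\to0$. The operators $F\mapsto M\nu[F]$ and $P$ converge in the Hilbert-Schmidt norm. By \eqref{moller}, $\nu$ converges uniformly to a positive constant. It therefore suffices to consider $\mu=0$, where $L$ is a compact perturbation of a negative constant.

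If $\mu=0$ and $L(M\psi)=0$, then $\psi$ is a locally integrable collision invariant. Its convolutions with smooth compactly supported functions on the Lorentz group are smooth collision invariants. By Lemma \ref{Lem invariants} these belong to $\operatorname{span}\{1,k^\alpha\}$, and so does $\psi$. Thus the null space of $L$ is the range of $P$, and $L-P\leq-c$.

To pass to $H_j$, $j\in\{\ell-1,\ell\}$, we write
\[
L-P=L_1+L_2,\qquad L_1=-\nu+\one_{|k|>R_0}K,\qquad L_2=\one_{|k|\leq R_0}K-P.
\]
By Lemma \ref{Lem splitting}, $L_1$ is inverted by the same Neumann series on $H_j$ and on $H(M)$, and $L_2$ is bounded from $H_j$ to $H(M)\subset H_j$. Let $\cG_M$ be the inverse of $L-P$ on $H(M)$. Then $L_1^{-1}-\cG_ML_2L_1^{-1}$ is a bounded right inverse of $L-P$ on $H_j$. If $(L-P)F=0$, then $F=-L_1^{-1}L_2F$ belongs to $H(M)$, and hence $F=0$.

In the variable $p$ the spaces $H_\ell$ for different $\tau$ coincide, and the Lorentz group acts on them by bounded operators. By Lemma \ref{Lem bilinear}, the conjugate of $L-P$ by a Lorentz transformation depends smoothly, in the operator norm, on $(\tau,x)$ and on the transformation. Moreover, all iterated commutators of $L-P$ with the fields $Y$ are uniformly bounded. Both properties pass to the inverse, since $[Y,\cG]=-\cG[Y,L-P]\cG$. Hence $\cG$ preserves $\cO^n$. The last statement follows from $PL=LP=0$.
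\end{proof}

\section{Solutions with data at the singularity}\label{Sec main}
We first show that the gas starts in equilibrium. We then solve the equations to infinite order and estimate the remainder. The main theorem is stated and proved in Section \ref{Sec existence}, and its consequences are discussed in Section \ref{Sec discussions}.

\subsection{Initial equilibrium}
Given $a$ and $\theta$, we call a pair $(\kappa,f)$ \emph{admissible} if $\kappa$ is symmetric, $\kappa\in\cO^1$ and $f-M_\theta\in\cO^1$.

\begin{lemma}\label{Lem equilibrium}
For every solution with an isotropic singularity there is a unique positive $\theta\in C^\infty(\Sigma)$ such that $(\kappa,f)$ is admissible.
\end{lemma}
\begin{proof}
Step 1. (Moments) By \eqref{B} we have $\cQ(f,f)\in\cO^1$. Taking the moments of \eqref{B} and using \eqref{moments D}, we find $V_0\langle f\rangle\in\cO^1$. Hence $\langle f\rangle$ differs from a smooth function of $x$ by an element of $\cO^1$. The Einstein equations and \eqref{R0} determine four of its components, so that
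\begin{equation}\label{limit moments}
\langle f\rangle-(N_0,0,3)\in\cO^1\quad\text{for some}\quad N_0\in C^\infty(\Sigma).
\end{equation}

Step 2. (The limit) Since $Z_{0i}=k^0\partial_{k^i}$, the Sobolev inequality on the ball with centre $k$ and radius $k^0/2$ gives
\begin{equation}\label{pointwise}
|F(k)|\leq C(k^0)^{-3/2}(1+k^0)^{-\ell}\quad\text{for}\quad F\in\cO^0,
\end{equation}
and such $F$ are bounded in $C^2_{\rm loc}(\bbr^3\setminus\{0\})$. Let $\tau_j\to0$ and $x_j\to x$. Along a subsequence, the functions $F_j(k)=f(\tau_j,x_j,k/\tau_j)$ converge in $C^1_{\rm loc}(\bbr^3\setminus\{0\})$ and in $L^1((1+|k|)dk)$ to some $F_\infty\geq0$. Its moments are $(N_0(x),0,3)$.

Let $\Pi_j$ be the collision measure at time $\tau_j$, regarded as a measure on quadruples $(k,k_*,k',k_*')$. Along a further subsequence, $\Pi_j$ converges vaguely to a measure $\Pi$. This limit has the two exchange symmetries and lies between $\sigma_1\Pi^0$ and $\sigma_2\Pi^0$, where $\Pi^0$ is the collision measure for $\mu=0$ and $\sigma=1$. For $\psi\in C_c(\bbr^3)$ we have
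\[
\int\big(\psi(k')-\psi(k)\big)F_j(k)F_j(k_*)\,d\Pi_j=\int\psi\,\cQ(F_j,F_j)\,dk=O(\tau_j).
\]
The $(k,k_*)$-marginals of the $\Pi_j$ are bounded by $C\,dk\,dk_*$, so we may pass to the limit. It follows that the finite measure $\Pi_\infty=F_\infty(k)F_\infty(k_*)\Pi$ has the same marginal in $k$ as in $k'$. By symmetry all four marginals agree. They are bounded by $CF_\infty dk$, and $F_\infty\log F_\infty$ is integrable by \eqref{pointwise}. Therefore
\[
\zeta=\frac{F_\infty(k')F_\infty(k_*')}{F_\infty(k)F_\infty(k_*)}\quad\text{satisfies}\quad\int\log\zeta\,d\Pi_\infty=0,\qquad\int\zeta\,d\Pi_\infty\leq\int d\Pi_\infty,
\]
where the inequality comes from the symmetry of $\Pi$. Since $\zeta-1-\log\zeta>0$ for $\zeta\neq1$, we get $\zeta=1$ almost everywhere for $\Pi_\infty$. As $\Pi\geq\sigma_1\Pi^0$ and $F_\infty$ is continuous, $\zeta=1$ for all collisions of non-parallel $k,k_*$ in the nonempty open set $\cU=\{F_\infty>0\}$.

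By Lemma \ref{Lem invariants}, $F_\infty$ is a positive multiple of $e^{\beta_\alpha k^\alpha}$ on each component of $\cU$. By continuity such a component is closed in $\bbr^3\setminus\{0\}$, and hence is all of it. Integrability and $J[F_\infty]=0$ force $\beta_0<0$ and $\beta_i=0$. The other two moments then show that $N_0(x)>0$ and
\[
F_\infty=(8\pi\theta^4)^{-1}e^{-|k|/\theta},\qquad\theta=1/N_0(x).
\]
This defines $\theta$, and no other choice is compatible with \eqref{limit moments}. Since the sequence was arbitrary, $r=f-M_\theta$ tends to zero in $L^1(dk)$, uniformly in $x$.

Step 3. (The rate) By \eqref{limit moments} and \eqref{M moments} we have $Pr\in\cO^1$. Since $Lr=\cQ(f,f)-\cQ(r,r)$ and $r=\cG(Lr-Pr)$, Lemma \ref{Lem inverse} gives
\begin{equation}\label{r equation}
r+\cG\cQ(r,r)\in\cO^1.
\end{equation}
We claim that $|\cQ(r,r)|_{\ell-1}\to0$. This is clear for the loss term. For the gain term, \eqref{carleman} and \eqref{pointwise} give, for every $\delta>0$,
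\[
|\cQ^+(r,r)(k)|\leq\frac C{|k|}\int\frac{|r(k')|}{|k-k'|}\,dk'\leq\frac C{|k|}\Big(\delta^{1/2}|r|_\ell+\delta^{-1}\|r\|_{L^1}\Big).
\]
Thus $\cQ^+(r,r)\to0$ in $L^2_{\rm loc}(\bbr^3)$. It is bounded in $H_\ell$, and the claim follows.

By \eqref{r equation} we now have $|r|_{\ell-1}\to0$. Then \eqref{tame} gives $|r|_\ell\leq C\tau+C|r|_{\ell-1}|r|_\ell$, whence $|r|_\ell\leq C\tau$. Finally, apply $Y^I$ to \eqref{r equation}. Each quadratic term has a bounded factor and a factor with fewer than $|I|$ derivatives. Induction on $|I|$ shows that $r\in\cO^1$.
\end{proof}

\subsection{Asymptotic solutions}
From now on $a$ and $\theta$ are fixed. We regard $\cE$ and $\cB$ as functions of the admissible pair $(\kappa,f)$. Let $I_3$ be the identity matrix, and define the linear map
\[
\cA(\kappa,N,J,\rho)=\Big(\kappa+\big(\tr\kappa-\tfrac13\rho\big)I_3,\ \theta^{-1}\tr\kappa,\ 0,\ 4\tr\kappa\Big).
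\]
It is triangular with respect to the splitting into the trace-free part of $\kappa$, the pair $(\tr\kappa,\rho)$, and $(N,J)$. Its eigenvalues on these three parts are $1$, $2$ and $0$. Hence, for $n\geq1$, the operator $V_0+\cA$ is a bijection of $\cO^n$, with inverse
\[
G\mapsto\int_0^1t^{\cA}\,G(t\tau)\,\frac{dt}t.
\]

\begin{lemma}\label{Lem difference}
Consider two admissible pairs whose difference $(\delta\kappa,\delta f)$ belongs to $\cO^n$, $n\geq1$. Then the differences of $\cE$ and $\cB$ satisfy
\begin{equation}\label{difference 1}
\delta\cE\in\cO^n,\qquad\delta\cB+\tau^{-1}L\delta f\in\cO^n.
\end{equation}
If in addition $(1-P)\delta f\in\cO^{n+1}$, then
\begin{equation}\label{difference 2}
\big(\delta\cE,\langle\delta\cB\rangle\big)-(V_0+\cA)\big(\delta\kappa,\langle\delta f\rangle\big)\in\cO^{n+1}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{frame}, the differences of $\hat e_i$, $\hat\Gamma$ and $\Ric(\gamma)$ belong to $\cO^n$. Let $\delta\cQ$ be the difference of the terms $\cQ(f,f)$. Modulo $\cO^{n+1}$, the formulas \eqref{E}, \eqref{B} and \eqref{moments D} give
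\begin{align*}
\delta\cE_{ij}&\equiv V_0\delta\kappa_{ij}+\delta\kappa_{ij}+(\tr\delta\kappa)\delta_{ij}-\hat T_{ij}[\delta f],\\
\delta\cB&\equiv D\delta f-\delta\kappa_{ij}k^j\partial_{k^i}M-\tau^{-1}\delta\cQ.
\end{align*}
Lemma \ref{Lem bilinear} gives $\delta\cQ\equiv L\delta f$, and \eqref{difference 1} follows.

The even part of $P\delta f$ is isotropic. Under the additional assumption we therefore have $\hat T_{ij}[\delta f]\equiv\frac13\rho[\delta f]\delta_{ij}$. The moments of $\delta\cQ$ vanish exactly. An integration by parts and \eqref{M moments} show that
\[
\big\langle-\delta\kappa_{ij}k^j\partial_{k^i}M\big\rangle\equiv(\theta^{-1},0,4)\tr\delta\kappa.
\]
Together with \eqref{moments D} this proves \eqref{difference 2}.
\end{proof}

We call an admissible pair an \emph{asymptotic solution} if it satisfies \eqref{einstein} and \eqref{boltzmann} up to flat errors.

\begin{lemma}\label{Lem asymptotic}
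An asymptotic solution exists, and any two asymptotic solutions differ by a flat pair.
\end{lemma}
\begin{proof}
For the pair $(0,M)$ we have $\cE,\cB\in\cO^1$ by \eqref{M moments}. Suppose that an admissible pair has $\cE,\cB\in\cO^n$. We correct it in two stages. First we add $(\delta\kappa,\delta f)\in\cO^n$, defined by
\[
(V_0+\cA)\big(\delta\kappa,\langle\delta f\rangle\big)=-\big(\cE,\langle\cB\rangle\big),\qquad\delta f=P\delta f.
\]
By Lemma \ref{Lem difference} the new pair has $\cE,P\cB\in\cO^{n+1}$ and $\cB\in\cO^n$. Then we add $\tau\cG\cB\in\cO^{n+1}$ to $f$. By \eqref{difference 1} with $n+1$ in place of $n$, this changes $\cB$ by $-(1-P)\cB$ modulo $\cO^{n+1}$, and it leaves $\cE$ in $\cO^{n+1}$. We have thus achieved $\cE,\cB\in\cO^{n+1}$.

Let $w_n\in\cO^n$ be the total correction made in the $n$-th step, and let $\chi$ be a smooth compactly supported function equal to $1$ near $0$. Choose $\varepsilon_n\to0$ so that $Y^I\big(\chi(\tau/\varepsilon_n)w_n\big)$ is bounded by $2^{-n}\tau^{n-1}$ for $|I|\leq n$. The pair $(0,M)+\sum_n\chi(\tau/\varepsilon_n)w_n$ is admissible, and it differs from the $n$-th corrected pair by an element of $\cO^n$. By \eqref{difference 1}, its errors $\cE$ and $\cB$ are flat.

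It remains to check the constraints. Let $\cR_{\alpha\beta}$ be $\tau^4$ times the difference of the two sides of \eqref{einstein}, so that $\cR_{ij}=\cE_{ij}$. By \eqref{R0} and \eqref{M moments} we have $\cR_{0\alpha}\in\cO^1$. The divergence of $T$ is flat, because $\cB$ is flat. By the contracted Bianchi identity, the tensor with components
\[
W_{00}=\tfrac12\tau^{-4}\cR_{00},\qquad W_{0i}=\tau^{-4}\cR_{0i},\qquad W_{ij}=\tfrac12\tau^{-4}\cR_{00}\delta_{ij}
\]
has flat divergence. Written out, this says that $(V_0+2)\cR_{00}$ and $V_0\cR_{0i}$ are, up to flat terms, linear combinations of $\cR_{0\alpha}$ and $E_j\cR_{0\alpha}$ with coefficients in $\cO^1$. Hence $\cR_{0\alpha}\in\cO^n$ with $n\geq1$ implies $\cR_{0\alpha}\in\cO^{n+1}$, and $\cR_{0\alpha}$ is flat.

Finally, suppose that two asymptotic solutions differ by $(\delta\kappa,\delta f)\in\cO^n$. This holds for $n=1$. From \eqref{difference 1} we get $L\delta f\in\cO^{n+1}$, and so $(1-P)\delta f=\cG L\delta f\in\cO^{n+1}$. Then \eqref{difference 2} gives $(\delta\kappa,\langle\delta f\rangle)\in\cO^{n+1}$. Thus the difference belongs to $\cO^{n+1}$, and the lemma follows by induction.
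\end{proof}

\subsection{Energy estimates}
We fix an asymptotic solution, with metric $\bar g$, frame $\bar e_\alpha$, distribution function $\bar f$ and flat error $\bar\cB$. We look for a solution
\[
g=\bar g+u,\qquad f=\bar f+\varphi.
\]
The tensor $u$ is identified with its components in the frame $\bar e_\alpha$, and we write $U=(u,V_\alpha u)$. The function $f$ refers to the $g$-orthonormal frame in which $e_0$ is normal to the slices and the $e_i$ are obtained from the $\bar e_i$ by the Gram-Schmidt process. A smooth function of $(\tau,x)$ and of further small arguments will be called \emph{regular} if it is bounded together with all its derivatives with respect to the $V_\alpha$ and those arguments.

We use the wave gauge relative to $\bar g$ \cite[Chapter 7]{HE}. Let $\Xi$ be the one-form dual to the $g$-trace of the difference of the connections of $g$ and $\bar g$. The reduced Einstein equations are
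\begin{equation}\label{reduced}
\Ric(g)_{\alpha\beta}-\nabla_{(\alpha}\Xi_{\beta)}=T_{\alpha\beta}-\tfrac12(\tr T)g_{\alpha\beta}+\Lambda g_{\alpha\beta}.
\end{equation}
The left side is the sum of $-\frac12g^{\delta\epsilon}\bar\nabla_\delta\bar\nabla_\epsilon u_{\alpha\beta}$, of terms quadratic in $\bar\nabla u$, and of terms linear in the curvature of $\bar g$. The fields $\tau^2\bar e_\alpha$ are regular combinations of the $V_\alpha$. The connection coefficients of $\bar g$ become regular after multiplication by $\tau^2$, and its curvature after multiplication by $\tau^4$. Hence \eqref{reduced}, multiplied by $\tau^4$ and normalized, has the form
\begin{equation}\label{wave}
A^{\alpha\beta}(\tau,x,u)V_\alpha V_\beta u=G\big(\tau,x,U,\hat T[\varphi]\big).
\end{equation}
Here $A$ and $G$ are regular, $G(\tau,x,0,0)$ is flat, $A^{00}=-1$, and $A$ differs from the Minkowski matrix by $O(\tau+|u|)$.

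Let $\Phi=(\tau e_0\tau)^{-1}$, which is a regular function of $(\tau,x,u)$ equal to $1$ for $u=0$. Multiplying \eqref{boltzmann} by $\tau^2\Phi$, we obtain $X_Uf=\tau^{-1}\Phi\cQ(f,f)$ with
\[
X_U=D+b^iV_i+c^{\alpha\beta}Z_{\alpha\beta}.
\]
The functions $b$ and $c$ are affine in $v$, and their coefficients are regular functions of $(\tau,x,U)$. For $U=0$ we recover \eqref{B}, so that the coefficients of $c$ then belong to $\cO^1$. The equation for $\varphi$ is
\begin{equation}\label{kinetic}
(X_U-\tau^{-1}L)\varphi=S,
\end{equation}
where
\begin{equation}\label{S}
\begin{split}
S={}&-\bar\cB-(X_U-X_0)\bar f+\tau^{-1}(\Phi-1)\cQ(\bar f+\varphi,\bar f+\varphi)\\
&+\tau^{-1}\Big(\cQ(\bar f-M,\varphi)+\cQ(\varphi,\bar f-M)+\cQ(\varphi,\varphi)\Big).
\end{split}
\end{equation}

We write $\|\varphi\|$ for the norm of $L^2(\Sigma;H_\ell)$ at a fixed time. The next lemma shows that, despite the factor $\tau^{-1}$, solutions of \eqref{kinetic} grow at most like a power of $\tau$.

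\begin{lemma}\label{Lem linear}
Let $U$ be smooth with $|U|+|V_iU|\leq\tau$, and let $\tau_0$ be small. For any source $S$, a solution of \eqref{kinetic} on $[t,\tau_0]$ satisfies
\[
\|\varphi(\tau)\|\leq C\Big(\frac\tau t\Big)^C\|\varphi(t)\|+C\int_t^\tau\Big(\frac\tau{t'}\Big)^C\|S(t')\|\,\frac{dt'}{t'},
\]
where $C$ and $\tau_0$ do not depend on $U$ or $t$.
\end{lemma}
\begin{proof}
We have $|b|\leq C$ and $|c|\leq C\tau$. The flow of $X_U$ moves momenta by Lorentz transformations, so it is defined on all of $[t,\tau_0]$. Its divergence with respect to $dx\,dk$ is bounded, and $|X_U\log(1+k^0)|\leq C$. We introduce the slightly hotter distribution
\[
M^\lambda=(8\pi\theta^4)^{-1}e^{-(1-\lambda\tau)k^0/\theta}.
\]
As long as $\lambda\tau\leq1/2$, we have
\[
-X_U\log M^\lambda\leq-\lambda\tau k^0/\theta+C\tau(1+k^0),
\]
with $C$ independent of $\lambda$. We fix $\lambda$ so large that the right side is bounded above, and we take $\tau_0\leq1/(2\lambda)$. Let $L^\lambda$ be the linearization of $\cQ$ at $M^\lambda$. As in Lemmas \ref{Lem bilinear} and \ref{Lem inverse}, it is bounded and nonpositive on $H(M^\lambda)$. Since $|M-M^\lambda|_\ell\leq C\tau$, the norm of $L-L^\lambda$ on $H_\ell$ is at most $C\tau$.

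Define $\varphi_1$ and $\varphi_2$ by $\varphi_1(t)=\varphi(t)$, $\varphi_2(t)=0$ and
\begin{align*}
X_U\varphi_1+\tau^{-1}\big(\nu-\one_{|k|>R_0}K\big)\varphi_1&=S+\tau^{-1}(L-L^\lambda)\varphi_2,\\
X_U\varphi_2-\tau^{-1}L^\lambda\varphi_2&=\tau^{-1}\one_{|k|\leq R_0}K\varphi_1.
\end{align*}
Let $\|\cdot\|_*$ be the norm of $L^2(\Sigma;H(M^\lambda))$, which dominates $\|\cdot\|$. All terms other than $X_U$ are bounded operators for the norm $\|\varphi_1\|+\|\varphi_2\|_*$, by \eqref{K pointwise}. The system is therefore solved by integration along the flow and iteration. The sum $\varphi_1+\varphi_2$ solves \eqref{kinetic}, so it equals $\varphi$. By Lemma \ref{Lem splitting}, there is a constant $c_0>0$ such that
\begin{align*}
V_0\|\varphi_1\|&\leq(C-c_0\tau^{-1})\|\varphi_1\|+C\|\varphi_2\|_*+\|S\|,\\
V_0\|\varphi_2\|_*&\leq C\|\varphi_2\|_*+C\tau^{-1}\|\varphi_1\|.
\end{align*}
For $y=\|\varphi_2\|_*+(C/c_0)\|\varphi_1\|$ the singular terms cancel, and $V_0y\leq C'(y+\|S\|)$. Gr\"onwall's inequality completes the proof.
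\end{proof}

\begin{proposition}\label{Prop flat}
The system \eqref{wave}, \eqref{kinetic} has a flat solution $(u,\varphi)$ for small $\tau$, and any two flat solutions agree for small $\tau$. The same holds for any system of the form \eqref{wave} in which $\varphi$ does not appear. It also holds for any system $V_0^2u=G(\tau,x,u,V_0u)$ with $G$ regular and $G(\tau,x,0,0)$ flat.
\end{proposition}
\begin{proof}
In this proof $Y$ stands for $E_i$ or $Z$ only. For $w=(u,\varphi)$ we put
\[
\|w\|_d=\sum_{|I|\leq d}\tau^{|I|}\Big(\|Y^IU\|_{L^2(\Sigma)}+\|Y^I\varphi\|\Big).
\]
For a pair of sources we define $\|(G,S)\|_d$ in the same way, with $G$ in place of $U$. By the Sobolev inequality,
\begin{equation}\label{sobolev}
\sup_\Sigma\tau^{|I|}\big(|Y^IU|+|Y^I\varphi|_\ell\big)\leq C\tau^{-2}\|w\|_{|I|+2}.
\end{equation}
Let $w$ be flat with $\|w\|_6\leq\tau^4$, so that Lemma \ref{Lem linear} applies for small $\tau$. We define $w^+=(u^+,\varphi^+)$ by the linear equations
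\begin{equation}\label{iteration}
A^{\alpha\beta}(\tau,x,u)V_\alpha V_\beta u^+=G\big(\tau,x,U,\hat T[\varphi]\big),\qquad(X_U-\tau^{-1}L)\varphi^+=S(w).
\end{equation}
In Steps 1 and 2 we take $d\geq6$ and $d'=\lfloor d/2\rfloor+3$. The constants there may depend on $d$ and on $\sup\tau^{-4}\|w\|_{d'}$.
\medskip

Step 1. (Sources) We claim that
\begin{equation}\label{sources}
\|(G,S)\|_d\leq C\big(\|w\|_d+\varepsilon_d(\tau)\big),
\end{equation}
where $\varepsilon_d(\tau)$ is independent of $w$ and is $O(\tau^n)$ for every $n$. We apply the chain rule and \eqref{leibniz}. In each product at most one factor from $w$ carries more than $d/2$ derivatives. We estimate the factor with the most derivatives in $L^2(\Sigma)$, and the others are $O(\tau^2)$ by \eqref{sobolev}. Each explicit factor $\tau^{-1}$ in \eqref{S} multiplies a term which is at least quadratic in $w$, or which contains $\bar f-M\in\cO^1$ or $\cQ(\bar f,\bar f)\in\cO^1$. This proves \eqref{sources}.
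\medskip

Step 2. (The linear problem) Consider the usual energy
\[
\int_\Sigma\Big(|V_0u^+|^2+A^{ij}V_iu^+\cdot V_ju^++|u^+|^2\Big).
\]
Since $[V_0,V_i]=V_i$ and the derivatives $V_\alpha A$ are bounded, its square root $y$ satisfies $V_0y\leq C(y+\|G\|_{L^2})$. This is the counterpart of Lemma \ref{Lem linear} for the wave equation.

We now commute \eqref{iteration} with $\tau^{|I|}Y^I$ for $|I|\leq d$. There are three kinds of commutators.
\begin{itemize}
\item The commutators with $D$ and $V_0$, and those among the fields $Y$, are bounded by $C\|w^+\|_d$.
\item By \eqref{leibniz}, the commutator $\tau^{|I|-1}[Y^I,L]\varphi^+$ contains at most $|I|-1$ derivatives of $\varphi^+$. It is therefore also bounded by $C\|w^+\|_d$.
\item In the remaining terms, $j\geq1$ derivatives $\tau Y$ fall on one of the coefficients $A$, $b$ or $\tau^{-1}c$, and at most $d+1-j$ fall on $(U^+,\varphi^+)$. Here we have written $cZ=(\tau^{-1}c)(\tau Z)$.
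\end{itemize}
In a term of the third kind with $j\leq d'-2$, the coefficient is bounded, by \eqref{sobolev} and because $c\in\cO^1$ for $U=0$. If $j\geq d'-1$, the coefficient is the sum of a bounded function and a function whose $L^2$ norm is at most $C\tau^{-1}\|w\|_d$. In the latter case we apply \eqref{sobolev} to the other factor, which carries at most $d'-3$ derivatives. Hence every smooth solution which is flat, or vanishes near $\tau=0$, satisfies
\begin{equation}\label{energy}
\|w^+(\tau)\|_d\leq C\int_0^\tau\Big(\frac\tau t\Big)^C\Big(\|w^+\|_d+t^{-3}\|w\|_d\|w^+\|_{d'-1}+\|(G,S)\|_d\Big)(t)\,\frac{dt}t.
\end{equation}

Multiply the sources in \eqref{iteration} by $1-\chi(\tau/\varepsilon)$. The resulting equations have a smooth solution which vanishes near $\tau=0$ and has all norms $\|\cdot\|_d$ finite. For $u^+$ this is the linear theory of wave equations. For $\varphi^+$ it follows by integration along the flow and iteration, since $L$ is bounded for each of these norms. The sources are flat, so \eqref{energy} and Gr\"onwall's inequality show that these solutions converge as $\varepsilon\to0$, with respect to every norm $\sup\tau^{-n}\|\cdot\|_d$. The derivatives in $\tau$ are recovered from the equations. Thus \eqref{iteration} has a unique flat solution.

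Combining \eqref{sources} and \eqref{energy} with Gr\"onwall's inequality, we obtain
\begin{equation}\label{main estimate}
\|w^+(\tau)\|_d\leq C_d\int_0^\tau\Big(\frac\tau t\Big)^{C_d}\big(\|w(t)\|_d+\varepsilon_d(t)\big)\,\frac{dt}t.
\end{equation}
For $d=6$ the middle term in \eqref{energy} is bounded by $\|w^+\|_6$, so $C_6$ does not depend on $w$. For $d\geq7$ we have $d'\leq d-1$, so $C_d$ depends on $w$ only through $\sup\tau^{-4}(\|w\|_{d-1}+\|w^+\|_{d-1})$.
\medskip

Step 3. (Iteration) Let $w_0=0$ and $w_{j+1}=w_j^+$. For $n\geq3C_d$, the integral operator in \eqref{main estimate} maps $t^n$ to a function bounded by $\tau^n/2$. Choose $n\geq\max\{4,3C_6\}$, and then $\tau_0\leq1$ so small that $\varepsilon_6\leq\tau^n$. By induction, $\|w_j\|_6\leq\tau^n$ for all $j$, so the sequence is well defined on $(0,\tau_0]$.

Suppose that $\tau^{-4}\|w_j\|_{d-1}$ is bounded uniformly in $j$ and $\tau$, where $d\geq7$. Then $C_d$ is independent of $j$, and for every $n\geq3C_d$ the same induction gives
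\[
\|w_j(\tau)\|_d\leq\tau^n\sup_{0<t\leq\tau_0}t^{-n}\varepsilon_d(t).
\]
Hence the $w_j$ are uniformly bounded in every norm $\sup\tau^{-n}\|\cdot\|_d$, on one and the same interval.

Next we subtract two consecutive equations \eqref{iteration}. By \eqref{sobolev}, the functions $V_iU_j$, $V_i\varphi_j$ and $Z\varphi_j$ are bounded uniformly on $\Sigma$. The differences of the coefficients therefore contribute at most $C\|w_j-w_{j-1}\|_0$. The same is true for the differences of the sources, by the argument of Step 1. We get
\[
\|(w_{j+1}-w_j)(\tau)\|_0\leq C\int_0^\tau\Big(\frac\tau t\Big)^C\|(w_j-w_{j-1})(t)\|_0\,\frac{dt}t.
\]
This is a contraction for the norm $\sup\tau^{-n}\|\cdot\|_0$ when $n\geq3C$. By interpolation the sequence converges in all the norms, and its limit is a flat solution. The same inequality, applied to two flat solutions, proves uniqueness.

For the last two statements of the proposition we omit $\varphi$ from the proof. For the ordinary differential equation we also take $U=(u,V_0u)$.
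\end{proof}

\subsection{Existence and uniqueness}\label{Sec existence}
The construction so far gives no information on the sign of $f$. It turns out that positivity is automatic.

\begin{lemma}\label{Lem positivity}
If an admissible pair satisfies $\cB=0$, then $f\geq0$ for small $\tau$.
\end{lemma}
\begin{proof}
Let $r=f-M$ and $f_\pm=\max\{\pm f,0\}$, and let $X$ be the transport operator in \eqref{B}. We have $f_+\leq M+|r|$ and $-\cQ^+(f,f)\leq\cQ^+(f_+,f_-)+\cQ^+(f_-,f_+)$. On the set $\{f<0\}$ it follows that
\[
\tau Xf_-\leq K^+f_--\nu f_-+\cQ^+(|r|,f_-)+\cQ^+(f_-,|r|)+|\nu[r]|f_-.
\]
The last three terms have norm at most $C\tau|f_-|_\ell$. Where $f<0$ we have $M\leq|r|$. Hence, for each $(\tau,x)$, the set $\Omega=\{k:f<0,\ |k|\leq R_0\}$ has measure at most $C\tau^2$. By \eqref{K pointwise},
\[
|\one_\Omega K^+f_-|_\ell\leq C|f_-|_\ell\Big(\int_\Omega|k|^{-2}dk\Big)^{1/2}\leq C\tau^{1/3}|f_-|_\ell.
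\]
On $|k|>R_0$ we use Lemma \ref{Lem splitting}. For small $\tau$ and some $c_0>0$ we obtain
\[
V_0\|f_-\|^2\leq(C-c_0\tau^{-1})\|f_-\|^2\leq0.
\]
Since $\|f_-\|\leq\|r\|\to0$ as $\tau\to0$, we conclude that $f_-=0$.
\end{proof}

We can now state the main result.

\begin{theorem}\label{Thm}
Let $\Sigma$ be a closed orientable three-manifold, and let $m\geq0$ and $\Lambda\in\bbr$. Suppose that the scattering kernel satisfies \eqref{kernel} and that $\ell$ satisfies \eqref{ell}. Then the following hold for the Einstein-Boltzmann system \eqref{einstein}--\eqref{boltzmann}.
\begin{itemize}
\item[(i)] Every solution with an isotropic singularity, in the sense of \eqref{metric} and \eqref{isotropic}, starts in local thermal equilibrium: there is a unique positive $\theta\in C^\infty(\Sigma)$ such that $f-M_\theta\in\cO^1$.
\item[(ii)] For every smooth Riemannian metric $a$ on $\Sigma$ and every positive $\theta\in C^\infty(\Sigma)$, there exist $\tau_0>0$ and a smooth solution on $(0,\tau_0]\times\Sigma$ of the form \eqref{metric} such that
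\[
\gamma-a\in\cO^1,\qquad f\geq0,\qquad f-M_\theta\in\cO^1.
\]
\item[(iii)] Two solutions with an isotropic singularity and the same data $(a,\theta)$ coincide for small $\tau$.
\end{itemize}
\end{theorem}
\begin{proof}
Part (i) is Lemma \ref{Lem equilibrium}. For the other parts we need the following changes of coordinates. For a flat function $\xi=(\xi^\alpha)$ of $(\tau,x)$, let
\[
\Psi_\xi(\tau,x)=\big(\tau(1+\xi^0),\exp_x(\tau\xi^iE_i)\big),
\]
where $\exp$ is the exponential map of $a$. For small $\tau$ this is a diffeomorphism between neighbourhoods of the singularity, and its inverse has the same form. It changes the frame components of the metrics considered here by flat terms. It replaces a distribution function in $\cO^0$ by its value at the point $\Psi_\xi(\tau,x)$ and at a Lorentz transformed momentum, where the transformation differs from the identity by a flat matrix. The polynomial weights at the old and new arguments are comparable, so this change is also flat by the mean value theorem.

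Suppose that $g$ differs by a flat tensor from the metric of an admissible pair. In local coordinates, $g^{-1}$ is $\tau^{-2}$ times a regular function, and the Christoffel symbols are $\tau^{-1}$ times a regular function. It follows that the curves $x=\text{const}$ are mapped by $\Psi_\xi$ to geodesics of $g$ with affine parameter $t=\tau^2/2$ if and only if
\begin{equation}\label{geodesic}
V_0^2\xi=G(\tau,x,\xi,V_0\xi),
\end{equation}
for a certain regular function $G$. The function $G(\tau,x,0,0)$ is flat, since it vanishes for a metric of the form \eqref{metric}. In the same way, for two such metrics whose difference is flat, the wave map equation for $\Psi_\xi$ has the form \eqref{wave} with the unknown $\xi$ and without $\varphi$.

We prove (ii). Take an asymptotic solution from Lemma \ref{Lem asymptotic}. Proposition \ref{Prop flat} gives a solution $(g,f)$ of \eqref{reduced} and \eqref{boltzmann} which differs from it by flat terms. The Boltzmann equation implies $\nabla_\alpha T^{\alpha\beta}=0$, so the Bianchi identity gives
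\[
\Box_g\Xi_\alpha+\Ric(g)_\alpha{}^\beta\,\Xi_\beta=0.
\]
After multiplication by $\tau^4$ this is a linear homogeneous system of the form \eqref{wave}, and $\Xi$ is flat. By uniqueness $\Xi=0$, so that $(g,f)$ solves \eqref{einstein}.

Let $\xi$ be the flat solution of \eqref{geodesic}, and put $g'=\Psi_\xi^*g$. The integral curves of $\partial_t$ are geodesics of $g'$. Hence $g'(\partial_t,\partial_t)$ is independent of $t$, and it equals its limit $-1$. Then $g'(\partial_t,E_i)$ is also independent of $t$, and it equals its limit $0$. Thus $g'$ has the form \eqref{metric}. Its frame \eqref{frame} differs from $\bar e_\alpha$ by flat terms, so the transformed solution is an admissible pair. Lemma \ref{Lem positivity} shows that its distribution function is nonnegative.

We prove (iii). Let $(g_1,f_1)$ and $(g_2,f_2)$ have the same data. Both are asymptotic solutions, so their difference is flat by Lemma \ref{Lem asymptotic}. By Proposition \ref{Prop flat} there is a flat $\xi$ such that $\Psi_\xi$ is a wave map from $g_2$ to $g_1$. We take $(g_1,f_1)$ as the background $(\bar g,\bar f)$. The push-forward of $(g_2,f_2)$ by $\Psi_\xi$ then satisfies $\Xi=0$, and so it defines a flat solution of \eqref{wave}, \eqref{kinetic}. For this background, zero is also a flat solution. By uniqueness, $\Psi_\xi$ maps $(g_2,f_2)$ to $(g_1,f_1)$.

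In particular $\Psi_\xi$ maps the curves $x=\text{const}$ to affinely parametrized geodesics of $g_1$. So $\xi$ solves \eqref{geodesic} for $g_1$, and the zero function does too. Therefore $\xi=0$, and the two solutions coincide.
\end{proof}

\subsection{Discussions}\label{Sec discussions}
The solutions of Theorem \ref{Thm} have a true curvature singularity, since the energy density behaves like $3\tau^{-4}$. The Weyl tensor is much less singular, and its limit can be computed from the data. We say that a solution has \emph{RW form} if $a$ has constant curvature, $\gamma$ is a function of $\tau$ times $a$, and $f$ depends only on $\tau$ and $|p|$. A circle denotes the trace-free part.

\begin{corollary}\label{Cor}
The solution with data $(a,\theta)$ satisfies $\gamma-a\in\cO^2$ and $f-M_\theta\in\cO^2$. As $\tau\to0$, the electric and magnetic parts of the Weyl tensor of $\tau^{-2}g$ converge to $\frac23\Ric^\circ(a)$ and to zero, respectively. The scalar curvature of $g$ satisfies
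\[
\tau^2\operatorname{Scal}(g)\to\frac{m^2}{2\theta^2}.
\]
The solution has RW form for small $\tau$ if and only if this limit of the Weyl tensor vanishes and $\theta$ is constant.
\end{corollary}
\begin{proof}
We may assume that $\Sigma$ is connected, as is implicit in the last statement. By \eqref{M moments}, the pair $(0,M)$ has $\cE\in\cO^2$, $\cB-\tau v^iE_iM\in\cO^2$ and $\langle\cB\rangle\in\cO^2$. We compare it with the solution by Lemma \ref{Lem difference} with $n=1$, as at the end of the proof of Lemma \ref{Lem asymptotic}. This shows that $\kappa$ and $r=f-M$ belong to $\cO^2$. The equation $\cB=0$ now gives
\[
(1-P)r-\tau^2\cG(v^iE_iM)\in\cO^3.
\]
The operator $\cG$ commutes with $k\mapsto-k$, so $\cG(v^iE_iM)$ is odd and does not contribute to $\hat T_{ij}$. Hence $\hat T^\circ_{ij}[f]\in\cO^3$. The trace-free part of \eqref{E} yields
\[
(V_0+1)\kappa^\circ+\tau^2\Ric^\circ(a)\in\cO^3,\quad\text{and so}\quad\kappa^\circ+\tfrac13\tau^2\Ric^\circ(a)\in\cO^3.
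\]
By the Gauss equation, the electric part of the Weyl tensor of $\tau^{-2}g$ is the trace-free part of
\[
\Ric(\gamma)+\tau^{-2}\Big((1+\tr\kappa)\kappa-\kappa^2-\tfrac12\hat T_{ij}[f]\Big),
\]
which tends to $\frac23\Ric^\circ(a)$. By the Codazzi equation, the magnetic part is $\pm\tau^{-1}\operatorname{curl}_\gamma\kappa=O(\tau)$. The formula for the scalar curvature follows from
\[
\operatorname{Scal}(g)=4\Lambda+m^2\tau^{-2}\int f\,\frac{dk}{k^0}.
\]

The limit of the Weyl tensor vanishes exactly when $a$ has constant curvature. If the solution has RW form, then $\theta^{-1}=\lim N[f]$ is constant. Conversely, let $a$ have constant curvature and let $\theta$ be constant. Then all the corrections in Lemma \ref{Lem asymptotic} are homogeneous and isotropic. So are the iterates in Proposition \ref{Prop flat}, because the linear equations \eqref{iteration} can then be solved within this class and their flat solution is unique. The final change of coordinates is a reparametrization of $\tau$. Thus the solution has RW form.
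\end{proof}

We may compare this with the other matter models. As for a perfect fluid, the metric $a$ is free and the initial distribution function is not, in agreement with the prediction of \cite{T03}. The Einstein equations fix the leading energy density. They do not fix the number of particles which share this energy, and that number density is $\tau^{-3}/\theta$ to leading order. The function $\theta$ therefore describes an entropy, or isocurvature, perturbation of arbitrary size. For each metric of constant curvature we obtain a family of inhomogeneous solutions, depending on a free function, whose Weyl tensor vanishes at the singularity. For massive particles $\theta$ can even be read off from the scalar curvature. Thus the rigidity which the Weyl curvature hypothesis enjoys for barotropic fluids \cite{AT1,CN} fails for a hard sphere gas, and $\theta$ measures this failure exactly.

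Some lower bound on the kernel at high energies is necessary for part (i) of Theorem \ref{Thm}. Indeed, for $\sigma=\varrho^{-b}$ with $1<b<2$ the initial distribution function need not be an equilibrium \cite{LNST}. We have not treated these kernels without symmetry, nor the intermediate range $0<b\leq1$. Our solutions are local in time, and we make no claim about singularities which are not isotropic. It would be interesting to continue the solutions constructed here into the dilute regime studied in \cite{L13}, and so to follow one gas from equilibrium at the big bang to its final state.

\end{document}
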